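\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,fullpage}
\newcommand{\E}{\mathbb E}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\dd}{\mathrm d}
\newcommand{\pv}{\mathrm{p.v.}}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\begin{document}

\title{Local equilibrium and hydrodynamics of multilevel Dyson Brownian motions}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
The description of a multilevel Dyson Brownian motion (MDBM) through Dyson Brownian motions and corners processes requires a Gibbs initial distribution. We study MDBMs with many levels outside of this class, for all $\beta>2$. First, we prove bulk universality from arbitrary initial conditions: the local statistics, averaged over time and over a slowly growing number of levels, approach mixtures of $\beta$-bead processes. Second, we prove a hydrodynamic limit for smooth non-Gibbs profiles. The limit shape solves a Hamilton-Jacobi equation of the anisotropic KPZ class, and its gradient selects the bead process. The dynamics has no comparison principle. We use instead a recursion for the logarithmic derivatives of its marginals.
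\end{abstract}

\maketitle

\section{Introduction}

Fix $\theta=\beta/2>1$, and let $\mathcal K_N$ be the Gelfand-Tsetlin cone of arrays $(x_i^k)_{1\le i\le k\le N}$ with $x_i^{k+1}\le x_i^k\le x_{i+1}^{k+1}$. The multilevel Dyson Brownian motion (MDBM) is the $\mathcal K_N$-valued solution of
\begin{equation}\label{SDE}
\dd X_i^k=b_i^k(X)\,\dd t+\dd B_i^k,\qquad b_i^k(x):=(\theta-1)\bigg(\sum_{j=1}^{k-1}\frac1{x_i^k-x_j^{k-1}}-\sum_{j\ne i}\frac1{x_i^k-x_j^k}\bigg),
\end{equation}
where the $B_i^k$ are independent standard Brownian motions. \textsc{Gorin} and \textsc{Shkolnikov} introduced it as the general $\beta$ version of the process of \textsc{Warren} \cite{Wa}, and proved weak existence and uniqueness from every interior point \cite[Theorem 4.1]{GS}. A law on $\mathcal K_N$ is called Gibbs if its lower levels are generated from the top one by the Dixon-Anderson kernels. \textsc{Budway} and \textsc{Shkolnikov} \cite[Theorem 1.1]{BS} showed for all $\theta>1$ that \eqref{SDE} preserves this class, and that within it each level is a Dyson Brownian motion (DBM).

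A Gibbs law is determined by $N$ of the $N(N+1)/2$ coordinates. For other initial conditions the levels need not be DBMs and no formula for the law is available. To our knowledge, nothing has been proved about their bulk behavior as $N\to\infty$. There are two basic questions. Does the MDBM relax locally to random matrix statistics, as \textsc{Dyson} \cite{Dy} predicted for a single level? And how does the random surface $(i,k)\mapsto X_i^k$ move on the macroscopic scale?

\medskip

We use units in which the particles are at distances of order $1$, so that the macroscopic length and time scales are $N$. Write
\[
r_i^k:=x_i^k-x_i^{k+1},\qquad q_i^k:=x_{i+1}^{k+1}-x_i^k,\qquad g_i^k:=x_{i+1}^k-x_i^k.
\]
The \textit{pattern seen from the site} $(i,k)$ is $(r_{i+j}^{k+l},q_{i+j}^{k+l})_{j,l\in\Z}$, with undefined entries set to $1$. It belongs to $\Omega:=((0,\infty)^2)^{\Z^2}$, which carries the product topology.

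For $\rho>0$ and $\alpha\in(0,1)$, the \textit{$\beta$-bead process} $\mathfrak B_{\rho,\alpha}$ is the following law on $\Omega$. The gaps on each level are those of the $\mathrm{Sine}_\beta$ process of density $\rho$ seen from a typical point. Level $k+1$ consists of the solutions $z$ of
\begin{equation}\label{bead}
\pv\sum_{j\in\Z}\frac{\xi_j}{z-x_j^k}=\theta\pi\rho\cot(\pi\alpha),
\end{equation}
where the $\xi_j$ are i.i.d.\ $\mathrm{Gamma}(\theta)$ and independent of the levels up to $k$. This process is due to \textsc{Boutillier} \cite{Bo} for $\beta=2$, and to \textsc{Najnudel} and \textsc{Vir\'ag} \cite{NV} in general. Let $\mathcal M$ be the set of mixtures of the laws $\mathfrak B_{\rho,\alpha}$, and let $\mathrm{dist}$ be a bounded metric for weak convergence.

\begin{theorem}\label{thm1}
Fix $\theta>1$, $A,T<\infty$ and integers $\ell_N\le N/2$ with $\ell_N\to\infty$. Let $X$ solve \eqref{SDE} from any interior point of $\mathcal K_N$ with coordinates in $[-AN,AN]$. Let $\mathcal E_N(t)$ be the empirical distribution of the patterns of $X(t)$ seen from the sites with $N-\ell_N<k\le N$. Then, uniformly in the starting point,
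\[
\lim_{N\to\infty}\frac1N\int_0^{TN}\E\big[\mathrm{dist}(\mathcal E_N(t),\mathcal M)\big]\,\dd t=0.
\]
\end{theorem}

Ratios of gaps within a level have the same law under all elements of $\mathcal M$. Their empirical statistics therefore converge to those of $\mathrm{Sine}_\beta$, whatever the initial condition. The sequence $\ell_N$ may grow arbitrarily slowly. Since lower levels evolve autonomously, the window can be placed at any macroscopic height.

For the DBM, Dyson's prediction was proved in \cite{ESY}, and in a sharp form in \cite{LSY}. The bead process is known to describe the Hermite corners process \cite{NV} and the minors of Wigner matrices \cite{Hu}. For lozenge tilings, which are discrete relatives of the case $\beta=2$, the classification of local states and their universality are due to \textsc{Sheffield} \cite{Sh} and \textsc{Aggarwal} \cite{Ag}.

\medskip

Our second result identifies $\rho$ and $\alpha$. On $\mathcal T:=\{(u,\kappa):0<u<\kappa\le1\}$, set
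\[
\chi_N(u,\kappa,t):=N^{-1}X_{\lceil uN\rceil}^{\lceil\kappa N\rceil}(Nt).
\]
Call a slope $p=(s,e)$ \textit{admissible} if $0<-e<s$. We associate with it $\rho=1/s$ and $\alpha=1+e/s$, and write $\mathfrak B_p:=\mathfrak B_{\rho,\alpha}$. The hydrodynamic equation is
\begin{equation}\label{HJ}
\partial_t\chi=v(\nabla\chi),\qquad v(p):=\theta\pi\rho\cot(\pi\alpha).
\end{equation}
One has $\det D^2v<0$, the defining property of the anisotropic KPZ class. The semicircle laws give the solution
\[
\chi^{\mathrm{sc}}=-2\sqrt{\theta\kappa(1+t)}\,\cos\phi,\qquad\text{where}\quad\pi u=\kappa(\phi-\sin\phi\cos\phi),\quad\phi\in(0,\pi).
\]
A \textit{regular solution} is a smooth solution of \eqref{HJ} on $\mathcal T\times[0,T]$ with admissible gradient that equals $\chi^{\mathrm{sc}}$ outside a compact subset. By the method of characteristics, every smooth admissible profile that equals $\chi^{\mathrm{sc}}(\cdot,0)$ outside a compact subset of $\mathcal T$ extends to a regular solution for some $T>0$.

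The interior of $\mathcal K_N$ is parametrized by numbers $\xi_j^k>0$ and $a_k\in\R$, $0\le k<N$, through
\begin{equation}\label{R}
R(z):=\frac{\prod_i(z-x_i^{k+1})}{\prod_j(z-x_j^k)}=z-a_k-\sum_{j=1}^k\frac{\xi_j^k}{z-x_j^k}.
\end{equation}
Likewise, a regular solution determines functions $\mathsf m>0$ and $\mathsf a$ (see Section \ref{sec5}) through
\begin{equation}\label{Rmacro}
\mathsf R_\kappa(z):=\exp\Big(\partial_\kappa\int_0^\kappa\log(z-\chi(u,\kappa,0))\,\dd u\Big)=z-\mathsf a(\kappa)-\theta\int_0^\kappa\frac{\mathsf m(u,\kappa)\,\dd u}{z-\chi(u,\kappa,0)}.
\end{equation}
The \textit{local equilibrium} of $\chi(\cdot,0)$ is the law under which these parameters are independent, $\xi_j^k$ is $N\mathsf m(j/N,k/N)$ times a $\mathrm{Gamma}(\theta)$ variable, and $a_k$ is normal with mean $N\mathsf a(k/N)$ and variance $N$. In general it is not Gibbs.

\begin{theorem}\label{thm2}
Fix $\theta>1$, let $\chi$ be a regular solution on $[0,T]$, and start $X$ from the local equilibrium of $\chi(\cdot,0)$. Then $\chi_N\to\chi$ in probability, uniformly on compact subsets of $\{0<u<\kappa<1\}\times[0,T]$.

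Moreover, pick a site $(i,k)$ and a time $t\in[0,T]$ uniformly at random. Then $(i/N,k/N,t)$ and the pattern of $X(Nt)$ seen from $(i,k)$ converge jointly in law. In the limit, the pattern has the conditional law $\mathfrak B_{\nabla\chi(u,\kappa,t)}$ given $(u,\kappa,t)$.
\end{theorem}

The lattice version of the case $\beta=2$ is the growth model of \textsc{Borodin} and \textsc{Ferrari} \cite{BF}. Hydrodynamic limits for it and for a related dynamics were proved in \cite{LeT}, \cite{LT} by means of a comparison principle. This tool is unavailable for \eqref{SDE}, where $\partial b_i^k/\partial x_j^k<0$ for $j\ne i$. In addition, the interaction is singular and of long range.

\begin{remark}
We do not prove convergence of local statistics at a fixed time or on a fixed level. We also do not treat \eqref{HJ} after shocks have formed, or the range $\beta\le2$.
\end{remark}

The framework of the proofs is the entropy method of \cite{GPV}, \cite{Ya}, combined with weak-strong uniqueness for measure-valued solutions as in \cite{BDS}. The main new ingredient is Lemma \ref{scores}. It shows that the logarithmic derivatives of the marginals of a law on $\mathcal K_N$ satisfy a discrete parabolic equation in which the level plays the role of time. The energy estimate for this equation forces them to be locally constant, and this yields \eqref{bead}. A second ingredient is an entropy inequality for each block of lower levels. Its flux term controls the unbounded speed $v$, which the entropy alone does not.

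\medskip

Section \ref{sec2} contains the static estimates and Section \ref{sec3} the entropy estimates. Theorems \ref{thm1} and \ref{thm2} are proved in Sections \ref{sec4} and \ref{sec5}. Appendix \ref{app} gives the characterization of $\mathrm{Sine}_\beta$ that we use.

\section{Preliminaries on the corners process}\label{sec2}

Constants $C$ may depend on $\theta,A,T$ and $\chi$, but not on $N$. Throughout, $V\in[N,CN]$, and $\nabla_k$ is the gradient in $x^k$. Let $\Delta(x):=\prod_{i<j}(x_j-x_i)$, and let $h^k:=\nabla\log\Delta(x^k)$, which satisfies $|h^k|^2=\sum_{i\ne j}(x_i^k-x_j^k)^{-2}=-\operatorname{div}h^k$. The Hermite corners process of variance $V$ has the density
\begin{equation}\label{mu}
\mu_V=\frac{e^{-|x^N|^2/2V}\,\Delta(x^N)^\theta}{(2\pi V)^{N/2}\,(V^\theta\Gamma(\theta))^{N(N-1)/2}}\prod_{k<N}\mathcal C_k^{\theta-1},\qquad\mathcal C_k:=\frac{\prod_{i,j}|x_i^{k+1}-x_j^k|}{\Delta(x^k)\Delta(x^{k+1})}.
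\end{equation}
These laws are consistent in $N$, and level $k$ has density proportional to $\Delta^\beta e^{-|x|^2/2V}$. With $\hat b^k:=(\theta-1)\nabla_k\log\mathcal C_k$, we have $\nabla_k\log\mu_V=b^k+\hat b^k$ for $k<N$, and $\nabla_N\log\mu_V=b^N+\theta h^N-x^N/V$.

When $k$ is fixed, we write $y=x^k$, $x=x^{k+1}$ and drop the superscripts. Define $w_i>0$ by $1/R(z)=\sum_iw_i/(z-x_i)$. The Dixon-Anderson change of variables (see, e.g., \cite{FR}) shows the following under $\mu_V$:
\begin{itemize}
\item The $\xi_j/V$ are $\mathrm{Gamma}(\theta)$ and $a$ is centered normal of variance $V$. They are independent of each other and of $x^{\le k}$.
\item The vector $w$ is $\mathrm{Dirichlet}(\theta,\ldots,\theta)$ and independent of $x^{\ge k+1}$.
\end{itemize}
Comparing residues and expansions at infinity in \eqref{R} gives
\begin{equation}\label{tele}
\prod_j\xi_j=\mathcal C_k\frac{\Delta(x)}{\Delta(y)},\qquad\prod_j\xi_j\prod_iw_i=\mathcal C_k^2,\qquad|x|^2=|y|^2+a^2+2\sum_j\xi_j.
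\end{equation}
With $E:=\{R<0\}=(-\infty,x_1)\cup\bigcup_j(y_j,x_{j+1})$ and $\Im z,\Im z'>0$, we also have
\begin{equation}\label{exp}
\log\frac{R(z)}{R(z')}=\int_E\Big(\frac1{u-z}-\frac1{u-z'}\Big)\dd u,\qquad\arg R(z)=\int_E\Im\frac1{u-z}\,\dd u.
\end{equation}

The central object is the matrix $P=P_k$ with the entries $P_{ji}:=\xi_jw_i/(x_i-y_j)^2$. Differentiating the equations $R(x_i)=0$ and $(1/R)(y_j)=0$ yields
\begin{equation}\label{P}
\begin{gathered}
\frac{\partial x_i}{\partial y_j}\Big|_{\xi,a}=\frac{\partial y_j}{\partial x_i}\Big|_w=P_{ji},\qquad\frac{\partial x_i}{\partial\xi_j}=\frac{w_i}{x_i-y_j},\qquad\frac{\partial x_i}{\partial a}=w_i,\\
\sum_iP_{ji}=1,\qquad\sum_jP_{ji}=1-w_i.
\end{gathered}
\end{equation}
In particular, $P$ and $P^\top$ are contractions in $\ell^1$ and in $\ell^2$.

\begin{lemma}\label{alt}
Merge $x$ and $y$ into $u_1<\cdots<u_{2k+1}$. Let $B_n$ be $b_i^{k+1}$ if $u_n=x_i$, and $\hat b_j^k$ if $u_n=y_j$.
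\begin{enumerate}
\item[(a)] For $m\le n$, $\big|\sum_{c=m}^nB_c\big|\le(\theta-1)\big((u_m-u_{m-1})^{-1}+(u_{n+1}-u_n)^{-1}\big)$.
\item[(b)] If $\{x_i,y_j\}=\{u_n,u_{n+1}\}$, then $P_{ji}\ge\frac{u_n-u_{n-1}}{u_{n+1}-u_{n-1}}\cdot\frac{u_{n+2}-u_{n+1}}{u_{n+2}-u_n}$.
\item[(c)] $\mathcal C_k\ge\prod_j(1/r_j+1/q_j)^{-1}$.
\end{enumerate}
Terms and factors involving an undefined point are omitted.
\end{lemma}

\noindent\textbf{Proof.} We have $B_n=(\theta-1)\sum_{c\ne n}(-1)^{n-c-1}/(u_n-u_c)$. On either side of $u_n$ the terms alternate and decrease in size, so every tail is bounded by its first term. In (a), the interactions within $\{m,\ldots,n\}$ cancel. The function $u\mapsto\sum_{c>n}(-1)^{c-n-1}/(u_c-u)$ is positive, increasing and at most $1/(u_{n+1}-u_n)$ for $u\le u_n$. Its values at $u_m,\ldots,u_n$ enter with alternating signs. The points on the left are treated in the same way, and (a) follows.

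For (b), the residue formulas express $P_{ji}$ as a product over the remaining points. The factors on the right are $\varphi(u_{n+2}),\varphi(u_{n+3})^{-1},\varphi(u_{n+4}),\ldots$, where $\varphi(u):=(u-u_{n+1})/(u-u_n)<1$ is increasing. Their product is at least $\varphi(u_{n+2})$, and the left side is symmetric. Finally,
\[
\mathcal C_k=\prod_j\frac{r_jq_j}{r_j+q_j}\ \prod_{j<l}\frac{(y_l-x_j)(x_{l+1}-y_j)}{(y_l-y_j)(x_{l+1}-x_j)},
\]
and each factor in the last product is at least $1$. \qed

\medskip

Now let $F=f\mu_V$ be a probability density with $\E|\nabla\log f|^2<\infty$. Here, derivatives are weak derivatives in the interior of $\mathcal K_N$, and $\E$ refers to $F$. Let $f_{\le k}$, $f_{\ge k}$, $f_k$ be the densities of the marginals of $F$ on $x^{\le k}$, $x^{\ge k}$, $x^k$ with respect to those of $\mu_V$. We define the \textit{scores}
\[
G_k:=\nabla_k\log f_{\le k},\qquad\hat G_k:=\nabla_k\log f_{\ge k},\qquad S_k:=\nabla\log f_k.
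\]

\begin{lemma}\label{scores}
For $1\le k<N$,
\begin{align*}
G_k&=\E\big[P_kG_{k+1}+\nabla_k\log f\,\big|\,x^{\le k}\big],\\
\hat G_{k+1}&=\E\big[P_k^\top\hat G_k+\nabla_{k+1}\log f\,\big|\,x^{\ge k+1}\big],\\
S_{k+1}&=\E\big[P_k^\top\hat G_k+G_{k+1}\,\big|\,x^{k+1}\big].
\end{align*}
\end{lemma}

\noindent\textbf{Proof.} In the coordinates $(x^{\le k},\xi,a)$, the function $f_{\le k}$ is the integral of $f_{\le k+1}$ against a fixed law of $(\xi,a)$. By \eqref{P}, the gradient of $f_{\le k+1}$ in $x^k$ at fixed $(\xi,a)$ is $\nabla_kf_{\le k+1}+P\nabla_{k+1}f_{\le k+1}$. This is integrable by downward induction on $k$, so Fubini's theorem lets us differentiate under the integral. Further, $\nabla_k\log f_{\le k+1}=\E[\nabla_k\log f\,|\,x^{\le k+1}]$, because under $\mu_V$ the law of $x^{\ge k+2}$ given $x^{\le k+1}$ does not involve $x^k$. This proves the first identity. The second is obtained in the same way in the coordinates $(w,x^{\ge k+1})$. The third is the second applied to $f_{\le k+1}$, for which $\hat G_k$ is replaced by $\E[\hat G_k\,|\,x^k,x^{k+1}]$. \qed

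\begin{lemma}\label{moments}
Let $\gamma:=\min(2,(1+\theta)/2)>1$. Then
\begin{align}
\E\big[|h^k|^2+N^{-2}|x^k|^2\big]&\le C\big(N+\E|S_k|^2\big),\label{m1}\\
\sum_j\E\big[(r_j^k)^{-\gamma}+(q_j^k)^{-\gamma}\big]&\le C\big(N+\E|S_k|^2+\E|S_{k+1}|^2+\E|G_{k+1}|^2\big).\label{m2}
\end{align}
\end{lemma}

\noindent\textbf{Proof.} Let $\psi:=\Delta^\theta e^{-|x|^2/4V}$. If $\sqrt{f_k}$ is smooth and compactly supported in the open Weyl chamber, integration by parts gives
\[
\tfrac14\E|S_k|^2\ge\E\Big[\frac{\nabla^2\psi}\psi\Big]=\E\Big[\theta(\theta-1)|h^k|^2+\frac{|x^k|^2}{4V^2}\Big]-\frac{k+\theta k(k-1)}{2V}.
\]
Such functions are dense in $H^1(\psi^2)$, since cutting off a bounded function at distance $\varepsilon$ from the walls costs $O(\varepsilon^{\beta-1})$. Fatou's lemma yields \eqref{m1}.

For \eqref{m2}, condition on all of $x^{\le k+1}$ except $x_{j+1}$, and put $d:=\min(1,g_j^k/2)$, with $d:=1$ if $j=k$. On $(0,d)$, the conditional density of $q=q_j$ has logarithmic derivative $(\theta-1)/q+\omega$. The alternating series bound shows that
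\[
|\omega|\le|G_{k+1,j+1}|+\theta|h_{j+1}^{k+1}|+|x_{j+1}|/V+C/d+C/g_j^{k+1}.
\]
Integrate by parts against $Z(q):=(q+\varepsilon)^{1-\gamma}-(d+\varepsilon)^{1-\gamma}$ on $(0,d)$. The boundary term at $0$ has a favorable sign, so that
\[
(\theta-\gamma)\,\E[(q+\varepsilon)^{-\gamma};q<d]\le\E\big[(q+\varepsilon)^{1-\gamma}|\omega|+Cd^{1-\gamma}(q+\varepsilon)^{-1};q<d\big].
\]
Young's inequality and $\varepsilon\downarrow0$ give $\E q^{-\gamma}\le C\,\E[d^{-\gamma}+|\omega|^\gamma]$. The same argument applies to $r_j$. We sum over $j$ and use \eqref{m1}. \qed

\medskip

We record a consequence. The conditional density of $x_i^k$ given the rest of $x^{\le k}$ has the logarithmic derivative
\begin{equation}\label{Gamma}
b_i^k+\Gamma_{k,i},\qquad\text{where}\quad\Gamma_k:=G_k+\theta h^k-x^k/V.
\end{equation}
By Lemmas \ref{alt}(a) and \ref{moments}, this density lies in $W^{1,1}$ and vanishes at the ends of its interval.

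\begin{lemma}\label{static}
Let $\mathcal J:=N^{-2}\sum_k\E[|G_k|^2+|\hat G_k|^2]+N^{-1}\E|\hat G_N|^2$. Then the relative entropy satisfies
\[
H(F|\mu_V)\le CN^2\log(2+\mathcal J)+\E|x^N|^2/2V.
\]
\end{lemma}

\noindent\textbf{Proof.} Conditioning reduces Shannon entropy. Hence $\E\log F$ is at most the sum over all sites of the expected logarithms of the conditional densities just discussed. Each of them is bounded by the $L^1$ norm of its derivative. Thus $\E\log F\le\sum_{i,k}\log\E|b_i^k+\Gamma_{k,i}|\le CN^2\log(2+\mathcal J)$ by Jensen's inequality and Lemmas \ref{alt}--\ref{moments}. The same lemmas bound $-\sum_k\E\log\mathcal C_k$.

In view of \eqref{mu}, it remains to consider
\[
\tbinom N2\log V-\log\Delta(x^N)=\sum_{i<j}\log\frac{j-i}{x_j^N-x_i^N}+O(N^2).
\]
Each fraction is at most the mean of $1/g_l^N$ over $i\le l<j$. The average of the fractions is therefore at most $CN^{-1}\sum_l1/g_l^N$. We conclude by Jensen's inequality and \eqref{m1}, since $S_N=\hat G_N$. \qed

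\section{Entropy estimates}\label{sec3}

Let $\mathbf P$ be the law of the MDBM started from $\mu_N$. By \cite[Theorem 1.1]{BS}, it has the law $\mu_{N+t}$ at time $t$, and its levels are DBMs. In this section, $X(0)$ has a density $f_0$ of finite entropy with respect to $\mu_N$. By weak uniqueness, $X$ has the law $f_0(X(0))\,\mathbf P$. Scores at time $t$ are taken with $V=N+t$, and $H_k(t)$ is the entropy of $X^{\le k}(t)$ relative to the corresponding marginal of $\mu_{N+t}$.

\begin{lemma}\label{fisher}
For $k\le N$ and $0\le t_1<t_2$,
\[
H_k(t_2)+\frac12\int_{t_1}^{t_2}\E|\nabla\log f_{\le k}|^2\,\dd t\le H_k(t_1),\qquad\int_{t_1}^{t_2}\E|\hat G_k|^2\,\dd t\le8H_N(t_1).
\]
\end{lemma}

\noindent\textbf{Proof.} We first check that $X^{\ge k}$ is Markov under $\mathbf P$. Particles of the same level never collide under $\mathbf P$. Away from such collisions the second sum in \eqref{SDE} is locally Lipschitz, while the first sum is decreasing in $x_i^k$. By Gronwall's lemma, each level is determined pathwise by its initial value, its Brownian motions and the level below. Thus $X^{>k}$ is driven by the DBM $X^k$ and by Brownian motions independent of it. Also, $X^{>k}(0)$ is conditionally independent of $X^k$ given $X^k(0)$. The Markov property follows.

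Let $Y(\tau)$ be the projection of $e^{-\tau/2N}X(Ne^{\tau/N}-N)$ to the levels $\le k$, or to the levels $\ge k$. This change of scale and time preserves the entropies and the integrals in the statement. Under $\mathbf P$, $Y$ is a stationary Markov process with a smooth invariant density $m$. In the interior of its state space it has unit diffusion matrix and smooth drift. By Girsanov's theorem, the law of $(Y(0),Y(\delta))$ dominates
\begin{equation}\label{gauss}
(1-o(1))\,m(y')\,(2\pi\delta)^{-d/2}e^{-|y-y'|^2/2\delta}\,\dd y\,\dd y',\qquad\delta\downarrow0,
\end{equation}
uniformly for $y'$ in an interior compact set and bounded $|y-y'|/\sqrt\delta$. Here $d$ is the dimension.

Consider the levels $\le k$, and let $\varphi_\tau$ be the density of $Y(\tau)$ relative to $m$. For $\tau>0$ it solves the forward equation in the interior, so it is smooth and positive there. Since $\varphi_{\tau+\delta}(Y(\delta))=\mathbf E[\varphi_\tau(Y(0))\,|\,Y(\delta)]$, the entropy lost during $[\tau,\tau+\delta]$ is the mean of $\mathrm{Ent}_\pi(\varphi_\tau)$, where $\pi$ is the law of $Y(0)$ given $Y(\delta)$. The functional $\mathrm{Ent}_\pi(\varphi)=\inf_{c>0}\int(\varphi\log(\varphi/c)-\varphi+c)\,\dd\pi$ is monotone in $\pi$. Inserting \eqref{gauss}, expanding $\varphi_\tau$ to first order, summing over a partition and exhausting the interior, we obtain the first inequality.

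Now consider the levels $\ge k$, and let $L$ be the generator of $Y$ in $L^2(m)$. For $g$ in its domain, \eqref{gauss} and the weak lower semicontinuity of norms of difference quotients give
\[
\langle-Lg,g\rangle=\lim_{\delta\downarrow0}\frac1{2\delta}\,\mathbf E\big[(g(Y(\delta))-g(Y(0)))^2\big]\ge\frac12\int|\nabla g|^2m.
\]
For a smooth vector field $Z$ with compact support in the interior, let $U_Z:=m^{-1}\operatorname{div}(mZ)-2|Z|^2$. Then $\int U_Zg^2m\le\frac12\int|\nabla g|^2m$. Hence $L+U_Z$ is dissipative and its Feynman-Kac semigroup is a contraction (cf.\ \cite{Wu}). It follows that $\mathbf E\exp\int U_{Z(\tau)}(Y(\tau))\,\dd\tau\le1$ for every step function $\tau\mapsto Z(\tau)$. The path after time $t_1$ has entropy $H_N(t_1)$ relative to $\mathbf P$. The entropy inequality thus gives $\E\int U_{Z(\tau)}(Y(\tau))\,\dd\tau\le H_N(t_1)$. The supremum of the left-hand side over $Z$ is $\frac18\int\E|\nabla\log f_{\ge k}|^2\,\dd t$. \qed

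\medskip

We also need a bound on the size of the configuration. The alternating series bound gives $b_k^k\le\theta-1$ whenever $q_{k-1}^{k-1}\ge1$. Follow the rightmost particle of level $k$ back to the last time when this gap was at most $1$, and then pass to level $k-1$. This shows that
\[
X_N^N(t)\le X_N^N(0)+N+(\theta-1)t+\max_{0=s_0\le\cdots\le s_N=t}\ \sum_k\big(B_k^k(s_k)-B_k^k(s_{k-1})\big).
\]
The maximum has the law of the largest eigenvalue of an $N\times N$ GUE matrix of variance $t$ \cite{Ba}. The leftmost particle is symmetric. Consequently,
\begin{equation}\label{size}
\big\||X(t)|_\infty\big\|_{L^n}\le\big\||X(0)|_\infty\big\|_{L^n}+C_nN,\qquad t\le TN,\quad n\ge1.
\end{equation}

\begin{proposition}\label{universal}
If $|X(0)|_\infty\le AN$, then $H_N(t)\le CN^2(1+N/t)$ for $0<t\le TN$. The constant does not depend on $H_N(0)$.
\end{proposition}

\noindent\textbf{Proof.} Let $\eta(t):=H_N(t)/N^2$, which is non-increasing. By Lemma \ref{fisher}, the integral of $\mathcal J$ over $[t,\infty)$ is at most $CN\eta(t)$. So $\mathcal J\le C\eta(t)^2$ at some time in $[t,t+N/\eta(t)]$. Lemma \ref{static} and \eqref{size} give
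\[
\eta\big(t+N/\eta(t)\big)\le C\log(2+\eta(t))\le\eta(t)/2,
\]
provided that $\eta(t)$ exceeds a constant $\eta_0$. Iterating, we see that $\eta$ drops below any $K\ge\eta_0$ within time $2N/K$. \qed

\section{Proof of Theorem \ref{thm1}}\label{sec4}

We start with a static criterion. In it, $F_N$ and $V$ may depend on an auxiliary random time, which is then included in $\E$. Stationarity, invariance and ergodicity on $\Omega$ always refer to the shift of the index $j$.

\begin{proposition}\label{criterion}
Let $\ell=\ell_N\to\infty$, $\ell\le N/2$, and suppose that the laws $F_N=f\mu_V$ satisfy
\begin{equation}\label{hyp}
\E\big[|\nabla\log f|^2+|\hat G_{N-\ell}|^2\big]=o(N\ell),\qquad\sum_{k=N-\ell}^N\E\big[|G_k|^2+|\hat G_k|^2\big]=O(N\ell).
\end{equation}
Pick a uniformly random site $(i,k)$ with $N-\ell<k\le N$. Then:
\begin{enumerate}
\item[(a)] $G_{k,i}-G_{k,i+1}\to0$ in $L^1$.
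\item[(b)] The patterns seen from $(i,k)$ are tight. Almost every ergodic component of any limit law is some $\mathfrak B_p$.
\item[(c)] Under this component, $b_i^k$ has mean $v(p)$. Up to a common factor, the $\xi_j$ are i.i.d.\ $\mathrm{Gamma}(\theta)$, and so are the $w_i$.
\end{enumerate}
\end{proposition}

\noindent\textbf{Proof.} We discard a bounded number of levels at both ends of the window.

\medskip\noindent\textbf{Step 1.} By Lemmas \ref{scores} and \ref{moments}, the variables $(h_i^k)^2$, $(g_i^k)^{-2}$, $(r_i^k)^{-\gamma}$, $(q_i^k)^{-\gamma}$ and $(x_i^k/N)^2$ have bounded means. Summation by parts shows the same for $g_i^k\min(i,k-i)/k$. This gives tightness. We pass to a limit jointly with $i/k$ and the variables $h_{i+j}^k$. The limit is stationary, and in almost every ergodic component $g$, $g^{-2}$, $h^2$, $1/r$ and $1/q$ are integrable.

The tails of the series for $b,\hat b$ and of the integrals in \eqref{exp} are uniformly small. So $b$, $\hat b$, the function $R$ up to a positive factor, and the ratios $\xi_{j'}/\xi_j$, $w_{i'}/w_i$ converge jointly with the pattern. Their limits are the corresponding functions of the limit pattern.

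\medskip\noindent\textbf{Step 2.} We show that the scores are locally constant. By \eqref{P},
\begin{align*}
D_k&:=|G_{k+1}|^2-|PG_{k+1}|^2\ge\sum_{j,i}P_{ji}\big(G_{k+1,i}-(PG_{k+1})_j\big)^2,\\
\hat D_k&:=|\hat G_k|^2-|P^\top\hat G_k|^2=\sum_{j,i}P_{ji}\big(\hat G_{k,j}-(P^\top\hat G_k)_i\big)^2+\sum_iw_i(P^\top\hat G_k)_i^2.
\end{align*}
With $\varepsilon_k^2:=\E|\nabla_k\log f|^2$, Lemma \ref{scores} gives
\[
\E D_k\le\E|G_{k+1}|^2-\E|G_k|^2+2\varepsilon_k\big(\E|G_{k+1}|^2\big)^{1/2}+\varepsilon_k^2.
\]
We sum over the window and use $G_N=\nabla_N\log f$ and \eqref{hyp}. This yields $\sum_k\E D_k=o(N\ell)$, and in the same way $\sum_k\E\hat D_k=o(N\ell)$.

By Lemma \ref{alt}(b) and Step 1, $1/P_{ii}$ and $1/P_{i,i+1}$ are tight. Hence neighboring entries of $G_{k+1}$, and of $P^\top\hat G_k$, differ by $o(1)$ in probability. Being bounded in $L^2$, these differences tend to $0$ in $L^1$. This proves (a). The last identity of Lemma \ref{scores} then gives $S_{k,i}-S_{k,i+1}\to0$ in $L^1$.

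The density of level $k$ has the logarithmic gradient $\beta h^k+S_k-x^k/V$. Integrating by parts along $\partial_i-\partial_{i+1}$, we find that the limit satisfies \eqref{KMS}. So Proposition \ref{sine} applies. In almost every ergodic component, each level is $\mathrm{Sine}_\beta$ and satisfies \eqref{rigid}. By interlacing, all levels have the same density $\rho$.

\medskip\noindent\textbf{Step 3.} We identify the weights. Fix a finite interval $I$ of labels around the random site, and let $\zeta_j:=\xi_j/\sum_{l\in I}\xi_l$ for $j\in I$. Under $\mu_V$, the vector $\zeta$ is Dirichlet distributed. It is independent of $x^{\le k}$, of $a$, of $\sum_{l\in I}\xi_l$ and of the remaining weights.

Keep the latter variables fixed, and let a dot denote $\partial_{\zeta_j}-\partial_{\zeta_{j+1}}$. From \eqref{P} and $\sum_ix_i=a+\sum_jy_j$, we get
\[
|\dot x_i|=\frac{g_j^k\sqrt{P_{ji}P_{j+1,i}}}{\sqrt{\zeta_j\zeta_{j+1}}},\qquad\sum_i\dot x_i=0.
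\]
The derivative of $\log f_{\le k+1}$ in this direction is $\sum_iG_{k+1,i}\,\dot x_i$. By the Cauchy-Schwarz inequality, its square is at most
\[
\frac{(g_j^k)^2}{\zeta_j\zeta_{j+1}}\sum_iP_{ji}\big(G_{k+1,i}-(PG_{k+1})_j\big)^2.
\]
The last sum tends to $0$ in $L^1$ by Step 2. We now integrate by parts against smooth compactly supported functions of $\zeta$ and of finitely many gaps of $x^{\le k}$, including $g_j^k$. In the limit, the conditional law of $\zeta$ given the levels up to $k$ has a constant density with respect to the Dirichlet law.

As $I$ is arbitrary, we can normalize $R$ so that the $\xi_j$ are i.i.d.\ $\mathrm{Gamma}(\theta)$ and independent of those levels. The product of an ergodic law with an i.i.d.\ law is ergodic. Therefore this remains true in almost every ergodic component.

The argument for $w$ is the same, with $x$ held fixed and $\hat G_k$ in place of $G_{k+1}$. The only difference is that $|\sum_j\dot y_j|=g_i^{k+1}\sum_{l\in I}w_l$ is not zero. The resulting term is controlled by the last sum in $\hat D_k$.

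\medskip\noindent\textbf{Step 4.} Fix an ergodic component and put the origin at $y_0$. By the ergodic theorem, the set $E=\bigcup_j(y_j,x_{j+1})$ has the same non-random density $\alpha_k\in(0,1)$ at $+\infty$ and $-\infty$. By \eqref{exp}, $\arg R(\mathrm i\eta)\to\pi\alpha_k$ and $|R(\mathrm i\eta)|=\eta^{o(1)}$ as $\eta\to\infty$. The Nevanlinna representation of $R$ thus has no linear term:
\[
R(z)=c_k-\pv\sum_j\frac{\xi_j}{z-y_j}.
\]
The series converges by \eqref{rigid} and independence. At $z=\mathrm i\eta$ it tends to $-\mathrm i\theta\pi\rho$ in probability. Hence $c_k=\theta\pi\rho\cot(\pi\alpha_k)$.

It remains to show that $c_k$ does not depend on $k$. The constant term of $R'/R$ at $y_j$ is $\hat b_j^k/(\theta-1)$, so that
\[
\hat b_j^k=-\frac{\theta-1}{\xi_j}\Big(c_k-\pv\sum_{l\ne j}\frac{\xi_l}{y_j-y_l}\Big).
\]
The left-hand side is integrable by Lemma \ref{alt}(a). The sum is independent of $\xi_j$, and its law is symmetric because $\mathrm{Sine}_\beta$ is invariant under reflection. As $\E[(\theta-1)/\xi_j]=1$, we obtain $\E\hat b_j^k=-c_k$. Lemma \ref{alt}(a) for long intervals then gives $\E b_i^{k+1}=c_k$.

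Finally, $\partial_{x_i^k}\log f\to0$ in $L^2$ by \eqref{hyp}. So the limit law satisfies
\[
\E\big[\partial_{x_i^k}\varphi+(b_i^k+\hat b_i^k)\varphi\big]=0
\]
for smooth compactly supported functions $\varphi$ of finitely many gaps, including the four adjacent to $x_i^k$. Since $1/r$ and $1/q$ are integrable, we can remove the cutoffs in these four gaps. Every invariant event is approximated by events that depend only on distant gaps. Thus $b_i^k+\hat b_i^k$ has mean zero in almost every ergodic component, which means that $c_{k-1}=c_k$. This proves (b) and (c). \qed

\medskip

\noindent\textbf{Proof of Theorem \ref{thm1}.} Fix any sequence of starting points. Choose $t_N\le1$ so small that, with probability $1-o(1)$, $X$ stays in a small interior ball up to time $t_N$. Given this event, $X(t_N)$ has a bounded density with compact support in the interior. We may therefore assume that $X(0)$ has finite entropy, at the cost of increasing $A$.

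Let $t$ be uniform in $[\varepsilon N,TN]$. By Proposition \ref{universal} and Lemma \ref{fisher}, each of $|\nabla\log f|^2$, $|G_k|^2$, $|\hat G_k|^2$ has mean $O(N)$. So \eqref{hyp} holds. The random measures $\mathcal E_N(t)$ are tight because their means are. Any limit is a random stationary law, and its mean has only bead processes as ergodic components. Such a random law lies in $\mathcal M$ almost surely. It remains to let $\varepsilon\downarrow0$. \qed

\begin{remark}
Proposition \ref{criterion} also gives universality for the ensembles with density proportional to $e^{-U}\mu_N$, where $U$ is any $C^1$ function with $\sum_k\max_i\|\partial_{x_i^k}U\|_\infty\le C$. Indeed, Lemma \ref{scores} and \eqref{P} bound all entries of $G_k$ and $\hat G_k$ by $C$.
\end{remark}

\section{Proof of Theorem \ref{thm2}}\label{sec5}

For an admissible slope $p=(s,e)$, let
\[
\sigma(p):=-\theta\log\frac{\sin(\pi\alpha)}{\pi\rho},\qquad W(s):=\frac{\theta^2\pi^2}{6s^2}.
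\]
Up to normalization, $\sigma$ is the known surface tension of the bead model (see, e.g., \cite{ST}). We use primes for derivatives in $p$. Direct computation gives
\begin{equation}\label{alg}
\partial_e\sigma=-v,\qquad\partial_e^2\sigma>0,\qquad\det\sigma''=W'',\qquad\sigma'\cdot p=-\theta,\qquad v'\cdot p=-v.
\end{equation}
In particular, $\sigma$ is strictly convex. Also, $\sigma'(p)$ has a negative inner product with every non-zero vector of the closed cone $\{0\le-e\le s\}$. The microscopic counterpart of $\int\sigma$ is
\[
\mathcal S_k:=H(X^{\le k}\,|\,\mu_N)-\E\Big[\frac{|X^k|^2}{2N}-\theta\log\Delta\Big(\frac{X^k}N\Big)\Big]-\theta(\log\theta-1)\binom k2.
\]
We set $\mathcal S(t):=N^{-3}\sum_k\mathcal S_k(Nt)$ and $\varpi:=1-\kappa$. Integrals without a domain are over $\mathcal T$.

\subsection{The initial law}
Let $\rho(x)$ be the density of the image of Lebesgue measure under $\chi(\cdot,\kappa,0)$. Extend $\alpha(x)$ by $1$ to the left of its support and by $0$ to the right. Then $\partial_\kappa\rho=-\partial_x\alpha$. Near the edges, $\alpha=1-\phi/\pi$ and $\pi\rho=\sqrt{\kappa/\theta}\,\sin\phi$, so $\alpha$ is H\"older continuous.

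Consequently, $\log\mathsf R_\kappa$ is continuous up to the real axis, where its imaginary part is $\pi\alpha$. This proves \eqref{Rmacro}, with
\begin{equation}\label{m}
\mathsf m=\frac{|\mathsf R_\kappa|\sin(\pi\alpha)}{\theta\pi\rho}.
\end{equation}
The function $\mathsf m$ is smooth in $\mathcal T$, equals $1$ for small $\kappa$, and is bounded above and away from $0$.

\begin{lemma}\label{initial}
All moments of $|X(0)|_\infty/N$ are bounded, $\E\int|\chi_N(\cdot,0)-\chi(\cdot,0)|\to0$, and
\[
\limsup_{N\to\infty}\mathcal S(0)\le\int\varpi\,\sigma(\nabla\chi(\cdot,0)).
\]
\end{lemma}

\noindent\textbf{Proof.} By \eqref{R}, $x^N$ is the spectrum of a symmetric matrix built by successive bordering. Each new column has the coordinates $\pm\sqrt{\xi_j}$ in an eigenbasis of the previous corner, and we take the signs to be independent and symmetric. For a fixed unit vector, the quadratic form is then a sum of sub-Gaussian martingale differences with total variance proxy $CN$. A net argument proves the first claim.

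For the second claim, let $\bar x_i^k:=N\chi((i-\frac12)/N,k/N,0)$. Fix $L$, let $k/N\to\kappa>0$, and let $\tilde x$ be the result of $L$ steps of the chain \eqref{R} started from $\bar x^k$. We claim that
\begin{equation}\label{consistent}
\limsup_{N\to\infty}N^{-1}\E|\tilde x-\bar x^{k+L}|_1\le C\sqrt L.
\end{equation}
By \eqref{P}, one step with fixed $(\xi,a)$ is a contraction in $\ell^1$ and in $\ell^2$. Moreover, $\sum_j\xi_j|\partial_{\xi_j}x|^2+|\partial_ax|^2=1$. The Poincar\'e inequalities for the Gamma and normal laws give $\sum_i\operatorname{Var}\tilde x_i\le CNL$. So \eqref{consistent} follows once $|\E\tilde x-\bar x^{k+L}|_1=o(N)$.

Let $i/N\to u\in(0,\kappa)$. Seen from $\bar x_i^k$, the starting level converges to $s\Z$. By interlacing, the next $L$ levels stay within $CL$ of it. In the equation $R(z)/N=0$, consider the terms at distance more than $M$. They have variance $O(1/M)$, and the displacements change them by $O(L/M)$. Letting $N\to\infty$ and then $M\to\infty$, we see that, together with $(z-a)/N$, they converge to $\Re\mathsf R_\kappa=\mathsf m\,\theta\pi\rho\cot(\pi\alpha)$.

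The limiting levels therefore solve \eqref{bead}, and their displacements are stationary in the label. By \eqref{exp}, the set $E$ has density $\alpha$ at each step. The mean displacement per step is thus $(\alpha-1)s=e$, that is, $\E\tilde x_i-\bar x_i^{k+L}\to0$.

By interlacing, the $\varepsilon N$ outermost labels contribute at most $CL$ times the length of the region that they occupy. This length is $o_\varepsilon(1)N$, because outside the support $R/N$ converges to $\mathsf R_\kappa\ne0$. Hence \eqref{consistent} holds.

By the $\ell^1$ contraction, the errors of consecutive blocks of $L$ levels at most add up. The lowest $\varepsilon N$ levels contribute $O(\varepsilon N^2)$. Letting $L\to\infty$ and $\varepsilon\downarrow0$, we obtain $\E|x^k-\bar x^k|_1=o(N^2)$ uniformly in $k$.

For the third claim, define
\[
\Lambda(\kappa):=\frac12\int_\R x^2\rho(x)\,\dd x-\frac\theta2\iint_{\R^2}\log|x-x'|\,\rho(x)\rho(x')\,\dd x\,\dd x'.
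\]
Expanding \eqref{Rmacro} at infinity gives $\partial_\kappa\Lambda=\mathsf a^2/2+\theta\int_0^\kappa(\mathsf m-\log|\mathsf R_\kappa|)\,\dd u$. By independence and \eqref{m}, the limit of $N^{-2}H(X^{\le\kappa N}(0)|\mu_N)$ is therefore
\[
\int_0^\kappa\Big(\frac{\mathsf a^2}2+\theta\int_0^{\kappa'}(\mathsf m-1-\log\mathsf m)\,\dd u\Big)\dd\kappa'=\Lambda(\kappa)+\theta(\log\theta-1)\frac{\kappa^2}2+\int_0^\kappa\!\!\int_0^{\kappa'}\sigma\,\dd u\,\dd\kappa'.
\]
By the lower semicontinuity of the log-gas energy, the expectation in $\mathcal S_{\kappa N}$ is at least $N^2(\Lambda(\kappa)-o(1))$. It is also at least $-CN^2$ for every $k$. We sum over $k$ using Fatou's lemma. \qed

\subsection{Measure-valued solutions}
We now have $H_N(0)=O(N^2)$. By Lemma \ref{fisher}, Proposition \ref{criterion} applies to each window $(2^{-n-1}N,2^{-n}N]$ of the corresponding lower subsystem, with time uniform in $[0,TN]$. Along a subsequence, the joint law in Theorem \ref{thm2} thus converges. Given $(u,\kappa,t)$, the limit pattern has the law $\int\mathfrak B_p\,\nu_{u,\kappa,t}(\dd p)$ for some probability measure $\nu_{u,\kappa,t}$. We write $\langle\cdot\rangle$ for the average under it.

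By Lemmas \ref{alt}(a) and \ref{moments}, the drift at a uniform site and time is bounded in $L^\gamma$. By \eqref{size}, the gaps there are bounded in $L^1$. The functions $\E\chi_N$ are bounded and monotone in $u$ and $\kappa$. So they converge along a further subsequence, in $L^1(\mathcal T)$ for every $t$, to some $\hat\chi$ with $\hat\chi(\cdot,0)=\chi(\cdot,0)$. Proposition \ref{criterion}(c) and Fatou's lemma for the gaps give
\begin{equation}\label{mv}
\partial_t\hat\chi=\langle v\rangle,\qquad\nabla\hat\chi=\langle p\rangle+\mathfrak d.
\end{equation}
Here $\mathfrak d$ is a measure with values in the cone $\{0\le-e\le s\}$.

\begin{lemma}\label{entropy}
For almost every $t$,
\[
\int\varpi\langle\sigma\rangle(t)+\int_0^t\!\!\int\Big\langle\frac{v^2}2+W\Big\rangle\le\int\varpi\,\sigma(\nabla\chi(\cdot,0)).
\]
\end{lemma}

\noindent\textbf{Proof. Step 1.} We bound $\mathcal S(t)$ from below. Split each level into blocks of $L$ labels and one shorter block. Let $\tilde\xi_j$ be the mean of $\xi$ over the block of $j$, and let $\Psi(x):=x-1-\log x$.

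Under $\mu_N$, Stirling's formula shows that $\exp((1-\varepsilon)\theta L\Psi(\tilde\xi/\theta N))$ has mean at most $C_\varepsilon$, uniformly in $L$. The same bound holds for $\exp((1-\varepsilon)a^2/2N)$. Moreover, $H(X^{\le k}|\mu_N)=O(N^2)$ by Lemma \ref{fisher}, \eqref{size} and \eqref{mu}. The entropy inequality gives
\[
H(X^{\le k}|\mu_N)\ge\E\sum_{l<k}\Big(\frac{a_l^2}{2N}+\theta\sum_j\Psi\Big(\frac{\tilde\xi_j^l}{\theta N}\Big)\Big)-\delta N^2,
\]
where $\delta:=C\varepsilon+C_\varepsilon/L+o(1)$. By \eqref{tele}, the sum telescopes to
\[
\mathcal S_k\ge-\theta\,\E\sum_{l<k}\Big(\log\mathcal C_l+\sum_j\log\frac{\tilde\xi_j^l}{\xi_j^l}\Big)-\delta N^2,\qquad\text{and}\qquad\log\mathcal C_l\le\frac12\sum_{j\le l}\log(\xi_jw_j).
\]
We have $\xi_jw_j=P_{jj}r_j^2$ and $\xi_{j+1}/\xi_j=P_{j+1,j+1}r_{j+1}^2/(P_{j,j+1}q_j^2)$. By Lemma \ref{alt}(b), the logarithms above are uniformly integrable.

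Under $\mathfrak B_p$, normalize $R$ as in Section \ref{sec4}. At $\mathrm i\infty$, the imaginary parts of $R$ and $-1/R$ tend to $\pi\rho\,\E\xi_j$ and $\pi\rho\,\E w_j$, respectively. Hence $\E\xi_j\,\E w_j=\sin^2(\pi\alpha)/(\pi\rho)^2$. With $c:=\log\theta-\E\log\xi_j$, Proposition \ref{criterion}(c) gives
\[
\tfrac12\E\log(\xi_jw_j)=-\sigma(p)/\theta-c,\qquad\E\log(\tilde\xi_j/\xi_j)\le c.
\]
Let $N\to\infty$, then $L\to\infty$, then $\varepsilon\downarrow0$. For every interval $I\subset[0,T]$, we obtain
\begin{equation}\label{lower}
\liminf_{N\to\infty}\int_I\mathcal S(t)\,\dd t\ge\int_I\int\varpi\langle\sigma\rangle.
\end{equation}

\medskip\noindent\textbf{Step 2.} We compute the flux of entropy through level $k$. Let $V=N+t$ and
\[
\Phi:=\frac{|x^k|^2}{2V}-\theta\log\Delta(x^k)+\frac{k+\theta k(k-1)}2\log V.
\]
By \eqref{mu}, $\mathcal S_k$ equals $H_k-\E\Phi$ up to a constant independent of time. It\^o's formula and an integration by parts based on \eqref{Gamma} give
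\[
\frac{\dd}{\dd t}\E\Phi=\E\big[\partial_t\Phi-\nabla\Phi\cdot\Gamma_k-\tfrac12\nabla^2\Phi\big].
\]
To justify this, replace $\log x$ by $\frac12\log(x^2+\varepsilon^2)$ in $\log\Delta$, and use \eqref{m1} for dominated convergence.

Next, $G_k=\Gamma_k+\nabla\Phi$ and $|\nabla\Phi|^2-\nabla^2\Phi+2\partial_t\Phi=\theta(\theta-1)|h^k|^2$. Keeping only the term $|G_k|^2$ in the first inequality of Lemma \ref{fisher}, we arrive at
\begin{equation}\label{flux}
\mathcal S_k(t)+\frac12\int_0^t\E\big[|\Gamma_k|^2+\theta(\theta-1)|h^k|^2\big]\le\mathcal S_k(0).
\end{equation}

\medskip\noindent\textbf{Step 3.} Include the entries of $\Gamma_k$ and $h^k$, which are bounded in $L^2$, in the local limit. By Proposition \ref{criterion}(a), the limit satisfies $\Gamma_i=\theta\mathfrak h_i+\bar\Gamma$, where $\bar\Gamma$ is invariant and $\mathfrak h$ is as in Proposition \ref{sine}.

By \eqref{Gamma}, $\Gamma_i+b_i$ is orthogonal to all bounded functions of $(u,\kappa,t)$ and of distant gaps in $x^{\le k}$. These variables determine $p$, so $\E[\bar\Gamma\,|\,u,\kappa,t,p]=-v(p)$. Since $\mathfrak h$ has ergodic average zero, Fatou's lemma and \eqref{pressure} bound the limiting flux per site from below by
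\[
\Big\langle\frac{v^2}2+\frac{\theta^2+\beta\theta(\theta-1)}2\cdot\frac{\pi^2\rho^2}{3(\beta-1)}\Big\rangle=\Big\langle\frac{v^2}2+W\Big\rangle.
\]
We sum \eqref{flux} over $k$ and combine the result with \eqref{lower} and Lemma \ref{initial}. \qed

\subsection{Weak-strong uniqueness}
A bar now indicates evaluation at $\bar p=\nabla\chi$. Let $\lambda:=\operatorname{div}\bar\sigma'$ and $J:=\varpi\bar\sigma'$. For $\chi^{\mathrm{sc}}$, one computes
\[
\bar\sigma'=\sqrt{\frac{\theta\kappa}{1+t}}\,\Big(\frac{\phi\cos\phi-\sin\phi}\pi,\ \cos\phi\Big),\qquad\lambda=0.
\]
Hence $\lambda$ has compact support. The fields $J$ and $\partial_tJ$ are continuous on the closed triangle and tangent to its boundary. The function $\bar W'$ is continuous there and vanishes on the sides $u=0$ and $u=\kappa$. Further, $\operatorname{div}J=\varpi\lambda+\bar v$ is bounded.

For the $2\times2$ matrix $Q:=\bar\sigma''D^2\chi$, we have $\lambda=\operatorname{tr}Q$, $\partial_t\bar\sigma'=Q\bar v'$ and $Q-(\operatorname{tr}Q)\,\mathrm{Id}=-\operatorname{adj}Q$. Since $\bar v'=-\bar\sigma''(0,1)^\top$, \eqref{alg} yields
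\[
\partial_t\bar\sigma'=\lambda\bar v'+(-\partial_\kappa\bar W',\ \partial_u\bar W').
\]
Thus $\partial_tJ-\varpi\lambda\bar v'+(\bar W',0)$ is continuous, divergence free and tangent to the boundary. Let $\psi$ be bounded, of bounded variation in $(u,\kappa)$, and such that $\partial_t\psi\in L^1$. The divergence theorem gives
\begin{equation}\label{linear}
\frac{\dd}{\dd t}\int J\cdot\nabla\psi=\int\varpi\lambda\,(\bar v'\cdot\nabla\psi-\partial_t\psi)-\int\big(\bar W'\partial_u\psi+\bar v\,\partial_t\psi\big).
\end{equation}
For $\psi=\chi$, the left-hand side vanishes by \eqref{alg}. This shows that $\int\varpi\lambda\bar v=\int(\bar W-\bar v^2/2)$, and so
\begin{equation}\label{smooth}
\frac{\dd}{\dd t}\int\varpi\bar\sigma=-\int\bar v\operatorname{div}J=-\int\Big(\frac{\bar v^2}2+\bar W\Big).
\end{equation}

Write $\sigma(p|\bar p):=\sigma(p)-\bar\sigma-\bar\sigma'\cdot(p-\bar p)$, and define $v(p|\bar p)$ and $W(s|\bar s)$ in the same way. Consider
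\[
\mathcal R(t):=\int\varpi\langle\sigma(p|\bar p)\rangle-\int J\cdot\mathfrak d=\int\varpi(\langle\sigma\rangle-\bar\sigma)-\int J\cdot\nabla(\hat\chi-\chi).
\]
Both $\int\varpi\langle\sigma(p|\bar p)\rangle$ and $-\int J\cdot\mathfrak d$ are non-negative. We combine Lemma \ref{entropy}, \eqref{mv}, \eqref{smooth}, and \eqref{linear} with $\psi=\hat\chi-\chi$. After dropping the non-positive terms $-\langle W(s|\bar s)\rangle$ and $\bar W'\mathfrak d_1$, we get for almost every $t$ that
\[
\mathcal R(t)\le\int_0^t\!\!\int\Big(\varpi\lambda\big(\langle v(p|\bar p)\rangle-\bar v'\cdot\mathfrak d\big)-\frac12\big\langle(v-\bar v)^2\big\rangle\Big).
\]

On the support of $\lambda$, the slope $\bar p$ ranges over a compact set of admissible slopes. There, $\sigma(p|\bar p)\ge c\min(|p-\bar p|^2,|p-\bar p|)$. It follows that, for every $\varepsilon>0$,
\[
|v(p|\bar p)|\le C_\varepsilon\,\sigma(p|\bar p)+\varepsilon(v-\bar v)^2,\qquad|\bar v'\cdot\mathfrak d|\le-C\bar\sigma'\cdot\mathfrak d.
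\]
Hence $\mathcal R(t)\le C\int_0^t\mathcal R$. Gronwall's lemma gives $\mathcal R=0$, so $\nu_{u,\kappa,t}$ is the point mass at $\nabla\chi$. As the subsequence was arbitrary, the second assertion of Theorem \ref{thm2} follows.

By Proposition \ref{criterion}(c), ergodicity and uniform integrability, averages of $b_i^k$ over long intervals of labels are close to $v(\nabla\chi)$ in $L^1$. Test \eqref{SDE} against a continuous function on $\mathcal T$. The Brownian terms vanish in the limit, and Lemma \ref{initial} shows that $\chi_N(\cdot,t)\to\chi(\cdot,t)$ weakly, uniformly in $t$, in probability. Monotonicity in $u$ and $\kappa$ upgrades this to locally uniform convergence. \qed

\appendix
\section{A Characterization of the Sine Process}\label{app}

The following statement is close in spirit to the work on DLR equations in \cite{DHLM} and to the uniqueness theorem of \cite{EHL}. We prove it in the form that we need. The proof borrows the loop equation argument of \cite{BMP} and the coupling of \cite{BEYY}.

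\begin{proposition}\label{sine}
Consider random finite configurations with sizes tending to infinity, labeled so that particle $0$ is a uniformly chosen one. Suppose that $\E h_0^2$ is bounded and that $(g_j,h_j)_{j\in\Z}$ converges in law. Suppose also that, in the limit, the gaps have a finite ergodic average $1/\rho$, and
\begin{equation}\label{KMS}
\E\big[(\partial_0-\partial_1)\varphi+\beta(h_0-h_1)\varphi\big]=0
\end{equation}
for all smooth compactly supported functions $\varphi$ of finitely many gaps, including $g_{-1},g_0,g_1$. Here $\partial_i=\partial/\partial x_i$.

Let $\mathfrak h_i$ be $h_i$ minus its ergodic average. Then, in almost every ergodic component, the gaps are those of $\mathrm{Sine}_\beta$ of density $\rho$, and
\begin{gather}
\rho(x_n-x_0)=n+O(|n|^{2/5})\quad\text{almost surely},\label{rigid}\\
\E\mathfrak h_0^2=\frac{\pi^2\rho^2}{3(\beta-1)},\qquad\E\sum_{l\ne0}(x_l-x_0)^{-2}=\beta\,\E\mathfrak h_0^2.\label{pressure}
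\end{gather}
\end{proposition}

\noindent\textbf{Proof. Step 1.} Put $x_0=0$ and $K_i:=\sum_{l\ne i}(x_i-x_l)^{-2}$. For a finite configuration, $\sum_iK_i=\sum_ih_i^2$. The function $m(z):=\sum_l(z-x_l)^{-1}$ satisfies
\begin{equation}\label{residues}
\sum_l\frac{h_l}{z-x_l}=\frac{m^2+m'}2,\qquad\sum_l\frac{h_l^2-K_l}{z-x_l}=\frac{m^3+3mm'+m''}3.
\end{equation}
We have $|x_l|\ge|l|/M$, where $M$ is a Hardy-Littlewood maximal function of $(1/g_j)$. This maximal function and those of $(h_j^2)$ and $(K_j)$ are tight. So all series whose terms are $O((1+h_l^2+K_l)/x_l^2)$ pass to the limit.

This applies to $h_i-h_j$, and to $m(z)-h_0$, which defines $m$ in the limit. It also applies to the differences of the identities \eqref{residues} at two points. Subtract the ergodic average of $h$ from both $h$ and $m$. The differenced identities remain valid, now with $\mathfrak h$ in place of $h$. Note that $\mathfrak h_i$, being an average of $h_i-h_j$ over $j$, is a function of the gaps.

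Since $1/g$ is integrable, \eqref{KMS} extends to bounded smooth cylinder functions with bounded derivatives. Summing its translates gives $\E[\partial_i\varphi+\beta(h_i-h_j)\varphi]=0$ for distant $j$. Averaging over $j$, we obtain
\begin{equation}\label{KMS2}
\E[\partial_i\varphi+\beta\mathfrak h_i\varphi]=0.
\end{equation}
We may multiply $\varphi$ by functions of distant gaps, so \eqref{KMS2} holds in almost every ergodic component. Fix such a component. For a finite window of labels, $\mathfrak h_i$ is the sum of the interactions inside the window and a field determined by the exterior. By \eqref{KMS2}, the conditional law of the window given its exterior is the log-gas whose density has the logarithmic gradient $\beta\mathfrak h$.

\medskip\noindent\textbf{Step 2.} We have $0<-\Im m(\mathrm i\eta)\le1/\eta+\pi M$. Taking imaginary parts in the first identity of \eqref{residues} gives
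\[
\Re m(\mathrm i\eta)=\frac{\sum_l\mathfrak h_l/(\eta^2+x_l^2)}{\sum_l1/(\eta^2+x_l^2)}-\frac{\Im m'(\mathrm i\eta)}{2\Im m(\mathrm i\eta)}.
\]
The first term is bounded by the one-sided maximal functions of $|\mathfrak h|$, and the second by $\min(M,1/\eta)$. Thus there is a $U\in L^2$ such that $|\Re m(\mathrm i\eta)|\le U$ for $\eta>0$ and $|m(\mathrm i\eta)|\le U$ for $\eta\ge1$. By the ergodic theorem, $m(\mathrm i\eta)\to-\mathrm i\pi\rho$ as $\eta\to\infty$.

The imaginary part of the second identity of \eqref{residues} now gives $\E[K_0-\mathfrak h_0^2]=\pi^2\rho^2/3$ in the limit $\eta\to\infty$. Integration by parts in $x_0$ gives $\E K_0=\beta\,\E\mathfrak h_0^2$. This proves \eqref{pressure}.

Next, fix $z=x_0+\mathrm i\eta$ with $\eta\ge1$, and let $z'=x_0+\mathrm i\eta'$. Define
\[
D:=m(z)^2+\pi^2\rho^2,\qquad\varphi:=\frac{\bar D}{\sqrt{1+\varepsilon|D|^2}},\qquad\psi_l:=\frac1{z-x_l}-\frac1{z'-x_l}.
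\]
The conditional density of each $x_l$ vanishes at the ends of its interval. Hence
\[
\sum_l\E\big[\partial_l(\psi_l\varphi)+\beta\mathfrak h_l\psi_l\varphi\big]=0,
\]
and the series converges absolutely by the $L^2$ maximal inequality. Here $\beta\sum_l\mathfrak h_l\psi_l$ is given by \eqref{residues}. For $\eta'\ge\eta$, we have $|\psi_l|\le2/\eta$, while $|m'(z)|$, $\sum_l|\partial_l\psi_l|$ and $\sum_l|\partial_lm(z)|$ are at most $2U/\eta$. Letting $\eta'\to\infty$ yields
\[
\E[D\varphi]\le C\,\E[|\varphi|U]/\eta+C\,\E[U^2]/\eta^2.
\]
As $|\varphi|^2\le D\varphi$, we get $\E|D|^2\le C/\eta^2$ when $\varepsilon\downarrow0$. Here and below, constants may depend on the component. Since $\Im m<0$, we have $|m-\mathrm i\pi\rho|\ge\pi\rho$. Therefore,
\begin{equation}\label{locallaw}
\E|m(\mathrm i\eta)+\mathrm i\pi\rho|^2\le C/\eta^2,\qquad\eta\ge1.
\end{equation}

\medskip\noindent\textbf{Step 3.} For $|n|\le L$ and $H:=L^{10}$, the argument principle gives
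\[
-\pi n=\int_0^H\Re\big[m(\mathrm i\eta)-m(x_n+\mathrm i\eta)\big]\,\dd\eta+\int_0^{x_n}\Im m(u+\mathrm iH)\,\dd u.
\]
The first integral has $L^2$ norm $O(\log L)$, by \eqref{locallaw} and stationarity. Outside an event of probability $O(1/L)$, we have $|x_{\pm L}|\le L^2$ and $|m(\mathrm iH)+\mathrm i\pi\rho|\le L^{-5}$. The second integral is then $-\pi\rho x_n+O(1)$, by Harnack's inequality.

We apply Chebyshev's inequality on a grid of labels with spacing $L^{2/5}$, and use monotonicity in between. This gives $\max_{|n|\le L}|\rho x_n-n|\le CL^{2/5}$, except with probability $O(L^{-1/5}\log^2L)$. The Borel-Cantelli lemma along dyadic $L$ proves \eqref{rigid}.

Consequently, $\pv\sum_l(z-x_l)^{-1}$ converges and tends to $-\mathrm i\pi\rho$ at $\mathrm i\infty$. It must then equal $m(z)$, and so $\mathfrak h_i=\pv\sum_{l\ne i}(x_i-x_l)^{-1}$.

\medskip\noindent\textbf{Step 4.} Take two components, possibly of different limits, and rescale them to $\rho=1$. Sample $x$ and $x'$ from them independently, with $x_0=x_0'=0$. Freeze the particles outside $I:=\{1,\ldots,n\}$. For $i\in I$, run the dynamics $\dd x_i=\theta\mathfrak h_i\,\dd t+\dd B_i$ in both systems, with the same Brownian motions. Since $\beta>1$, there are no collisions, and both laws are preserved.

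Let $\delta_l:=x_l-x_l'$ and $B_{il}:=((x_i-x_l)(x_i'-x_l'))^{-1}>0$. Then $\dd\delta_i=\theta\sum_lB_{il}(\delta_l-\delta_i)\,\dd t$, so that
\[
\frac1{2\theta}\frac{\dd}{\dd t}\sum_{i\in I}\delta_i^2\le-\sum_{i=1}^{n-1}\frac{(g_i-g_i')^2}{g_ig_i'}+\frac14\sum_{i\in I,\,l\notin I}B_{il}\delta_l^2.
\]
By \eqref{rigid}, the event that $\delta_l^2\le K|l|^{4/5}$ for all $l\notin I$ has probability close to $1$ when $K$ is large, uniformly in $n$. This event depends only on the exteriors. By Jensen's inequality, $\E B_{il}\le C(i-l)^{-2}$. On the event, the last sum thus has expectation $O(Kn^{4/5}\log n)$.

Given the exteriors, $\sum_{i\in I}\delta_i^2$ is bounded, so its long-time average derivative is zero. Evaluating at a suitable random time, we obtain couplings in which $n^{-1}\sum_i(g_i-g_i')^2/(g_ig_i')\to0$ in probability. By stationarity, the two gap sequences have the same law.

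Finally, the Hermite $\beta$ ensembles satisfy the hypotheses, by \eqref{m1} with $S_k=0$. Their local limit is a mixture of dilations of $\mathrm{Sine}_\beta$, by \cite{VV} and the semicircle law. This identifies the common law. \qed

\end{document}
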